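# Finitely many boundary measurements do not determine an analytic inclusion in the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** A planar body of conductivity 1 contains an unknown inclusion of known conductivity $k\ne1$. We prove that, for every body, every $k$ and every finite set of applied voltages or currents, there are arbitrarily many distinct simply connected inclusions with real-analytic boundary that produce exactly the same measurements. They can be chosen close in area to any given smooth simply connected inclusion, or almost disjoint from one another. This gives a negative answer, in the plane, to the uniqueness problem with one measurement and to Alessandrini's inclusion problem with finite data.

## 1. Introduction

Let $\Omega\subset\mathbb R^2$ be a bounded Lipschitz domain and let $k>0$, $k\neq1$. For $D\Subset\Omega$ consider
$$\operatorname{div}\big((1+(k-1)\chi_D)\nabla u\big)=0\ \text{ in }\Omega,\qquad u=\varphi\ \text{ on }\partial\Omega,$$
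and put $\Lambda_D\varphi=\partial_\nu u|_{\partial\Omega}$. A *measurement* is a full Cauchy pair $(\varphi,\Lambda_D\varphi)$. Reconstruction methods such as the total variation method of Hinze, Kaltenbacher and Quyen [13] seek piecewise constant conductivities from one or finitely many measurements. Whether such data determine $D$ has been studied since the 1980s [10, 11].

**Previous results.**

* The whole map $\Lambda_D$ determines $D$ (Isakov [14]). In the plane the whole map determines any bounded, uniformly positive scalar conductivity (Astala–Päivärinta [7]).
* One measurement determines a convex polyhedron, under conditions on its size or on the input (Friedman–Isakov [11], Barceló–Fabes–Seo [8]), or a disc (Kang–Seo [15]). Two suitable measurements determine a polygon (Seo [17]).
* For general shapes, local uniqueness holds in the plane for suitable inputs (Alessandrini–Isakov–Powell [4]). Alessandrini and Isakov [3] showed that nonuniqueness forces parts of the boundaries to be analytic.
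* Harrach [12] recently proved that one generic current determines every piecewise polynomial conductivity on an unknown polyhedral subdivision. Alberti, Sanna and Santacesaria [1] have related results for finite-dimensional classes.

Global uniqueness for general shapes has remained open, even for one measurement; see [19]. Alessandrini [2, Problem 3.2] asks whether a smooth simply connected planar inclusion is determined by two measurements when $(\varphi_1,\varphi_2)$ maps $\partial\Omega$ homeomorphically onto a convex curve. We show that no finite choice of inputs works.

**Theorem 1.** *Let $\varphi_1,\dots,\varphi_N\in H^{1/2}(\partial\Omega)$ be arbitrary and let $m\ge2$. There are pairwise distinct domains $D_1,\dots,D_m\Subset\Omega$, each the interior of a regular real-analytic Jordan curve, such that*
$$\Lambda_{D_1}\varphi_j=\dots=\Lambda_{D_m}\varphi_j\qquad(j=1,\dots,N).$$
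*Given a smooth Jordan domain $Q\Subset\Omega$ and $\eta>0$, one can also arrange either one of the following:*

*(a) $|D_\alpha\triangle Q|<\eta$ for all $\alpha$;*

*(b) $|D_\alpha|>|Q|/m-\eta$ and $|D_\alpha\cap D_{\alpha'}|<\eta$ for all $\alpha\ne\alpha'$.*

*The same holds if finitely many currents are prescribed and the voltages are measured.*

In particular, the Kohn–Vogelius functional of [13], with zero source and any finite set of inputs, can have arbitrarily many zeros among analytic Jordan inclusions. Also, the polyhedral hypothesis in [12] cannot be replaced by analyticity of the interfaces. Our inclusions are far from convex and we give no bound on their perimeter. Convex inclusions and higher dimensions are not treated.

**Method.** We surround a disc $K_\alpha$ by $N$ thin rings, whose thicknesses are governed by $N$ free functions holomorphic outside $K_\alpha$. Together with finitely many small discs, these rings can produce any small change of the $N$ exterior fields that has its singularities in $K_\alpha$ and respects reciprocity. Cutting and joining the rings to form a Jordan domain creates singularities outside $K_\alpha$. We use $m$ overlapping discs and place the cuts of each inclusion inside all the other discs, so that the other inclusions can reproduce their effect. A fixed point argument makes the match exact.

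The overlapping geometry is suggested by the Jordan domains with equal exterior logarithmic potentials of Sakai [16] and Zalcman [20]. Multiple coatings [5] and fixed point arguments [9] have been used before to match finitely many *scalar* data. Here each measurement imposes infinitely many conditions.

## 2. Preliminaries

We treat prescribed voltages and return to currents at the end. By linearity we may assume that $N\geq1$ and that the $\varphi_j$ are real and linearly independent modulo constants.

### 2.1. Complex potentials and the background medium

Choose a simply connected domain $U$ with $\overline Q\subset U\subset\Omega$. Identify it conformally with $\{|z|<R\}$ so that $\overline Q\subset\{|z|<r\}$, where $r<1<R$. Fix $R_1\in(1,R)$. Scalar conductivities are unchanged by this identification, and discs, circles and matrices will refer to the coordinate $z$. All our conductivities are symmetric, have eigenvalues between 1 and $k$, and equal 1 outside a compact subset of $\{|z|<R_1\}$.

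A solution of $\operatorname{div}(\gamma\nabla u)=0$ in a disc has a stream function $v$ with $(v_y,-v_x)=\gamma\nabla u$. Its *potential* $f=u+iv+\mathrm{const}$ is continuous. With $\mu=(1-k)/(1+k)$, so that $0<|\mu|<1$,
$$f\text{ is holomorphic where }\gamma=1,\qquad f-\mu\bar f\text{ is holomorphic where }\gamma=k. \tag{1}$$
Let $f^\gamma:U\to\mathbb C^N$ be the vector of potentials for the data $\varphi_j$, normalized by $f^\gamma(r)=0$. Write $f^D$ if $\gamma=1+(k-1)\chi_D$.

Besides the Schauder–Tychonoff theorem, we use two standard facts.

**(S1)** $H$-convergence is local and is implied by convergence in measure. If $\gamma_n$ $H$-converges to $\gamma$, the solutions and their fluxes converge weakly [18]. Interior Hölder estimates for $u$ and $v$ then give $f^{\gamma_n}\to f^\gamma$ locally uniformly in $U$. Fine periodic layers $H$-converge to the diagonal matrix of the harmonic and arithmetic means.

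**(S2)** Consider measurable complex dilatations supported in a fixed disc and bounded by $1/2$. Each belongs to a unique quasiconformal homeomorphism $\Theta(z)=z+O(1/z)$ of $\mathbb C$. If the dilatations converge almost everywhere, the maps converge uniformly [6, Chapter 5].

In case (a) put $Q^n_\alpha=Q$. In case (b) let $Q_\alpha^n$ be the part of $Q$ where the fractional part of $n\operatorname{Re}z$ lies in $(\frac{\alpha-1}m,\frac\alpha m)$. In both cases $1+(k-1)\chi_{Q^n_\alpha}$ $H$-converges in $Q$ to a matrix $\gamma_Q$ independent of $\alpha$.

Fix an open disc $O\Subset\{|z|<r\}\setminus\overline Q$ whose area in $\Omega$ is less than $\eta/4$. Our background medium is
$$\gamma_0=\gamma_Q\text{ in }Q,\qquad \gamma_0=k\text{ in }O,\qquad\gamma_0=1\text{ elsewhere}.$$
Let $u^0$ be its vector of solutions, $f^0=f^{\gamma_0}$, and $G=U\setminus(\overline O\cup\overline Q)$.

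**Lemma 2.** *Let $f,\tilde f$ be potentials of $\gamma_0$-solutions in a disc in $U$ containing $\{|z|\le r\}$. If $\tilde f'=if'$ on a nonempty open subset of $G$, then both are constant. Consequently the $(f^0_j)'$ are linearly independent over $\mathbb C$ on every nonempty open subset of $G$.*

*Proof.* By analytic continuation, $\tilde f-if$ is constant on $\partial O$. It is harmonic in $O$, hence constant there. In $O$ write $f=g+\mu\bar g$ and $\tilde f=\tilde g+\mu\overline{\tilde g}$ with $g,\tilde g$ holomorphic. Then $(\tilde g-ig)+\mu\overline{(\tilde g+ig)}$ is constant, so $g'=\tilde g'=0$. Thus $f,\tilde f$ are constant on $\overline O$. They are constant outside $Q$ by Morera's theorem and analytic continuation, and in $Q$ by uniqueness for the Dirichlet problem.

Apply this to the real and imaginary parts of the coefficients of a complex linear relation. Each part gives a real combination of the $u_j^0$ that is constant in $U$, hence in $\Omega$. Its coefficients therefore vanish. ∎

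### 2.2. Principal parts and reciprocity

For $F$ holomorphic near a circle, let $PF$ be the part of its Laurent series with negative powers. It is holomorphic outside the circle and vanishes at infinity. It is given by a Cauchy integral, so the contour may be deformed. On a fixed annulus, $P$ is bounded in the supremum norm. Taking $P$ on $|z|=R_1$, define
$$S(\gamma)=P(f^\gamma-f^0),\qquad S(D)=P(f^D-f^0).$$

For functions harmonic near a circle put $[a,b]=\oint(a\,\partial_\nu b-b\,\partial_\nu a)$. For single-valued holomorphic functions,
$$[\operatorname{Re}F,\operatorname{Re}H]=\operatorname{Im}\oint F\,dH. \tag{2}$$
Let $h_j$ be holomorphic in $U$, with real part the harmonic extension of $\varphi_j$. For $\mathbb C^N$-valued $Y$, holomorphic near $\{|z|\ge R_1\}$ and zero at infinity, put
$$\omega(Y)_{jl}=\operatorname{Im}\oint_{|z|=R_1}(Y_j\,dh_l-Y_l\,dh_j).$$

**Lemma 3.** *We have $\omega(S(\gamma))=0$. If $S(\gamma)=S(\gamma')$, then $\Lambda_\gamma\varphi_j=\Lambda_{\gamma'}\varphi_j$ for all $j$.*

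*Proof.* By (2) and Green's formula,
$$\operatorname{Im}\oint S(\gamma)_j\,dh_l=-\langle(\Lambda_\gamma-\Lambda_{\gamma_0})\varphi_j,\varphi_l\rangle,$$
which is symmetric in $j,l$. If $S(\gamma)=S(\gamma')$, the difference of the solutions outside $\{|z|<R_1\}$ extends to a harmonic function in $H^1_0(\Omega)$, so it vanishes. ∎

Polynomials in $1/z$ without constant term are dense among the above $Y$. So there is a finite-dimensional real space $\mathcal N$ of such vector polynomials that $\omega$ maps bijectively onto its whole range. Let $\Pi$ be the projection onto $\ker\omega$ along $\mathcal N$. Write $Y\equiv Y'$ if $Y-Y'\in\mathcal N$.

### 2.3. Dipole fields

Let $J$ be holomorphic near a circle $C\subset G$. There is a unique function $\mathcal E_CJ$ with these properties: it solves the $\gamma_0$-equation off $C$, it vanishes on $\partial\Omega$, and its outer and inner parts extend harmonically across $C$ with difference $\operatorname{Re}J$. To construct it, cut off $\operatorname{Re}J$ on the outer side of $C$ and correct by an element of $H_0^1(\Omega)$.

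The map $\mathcal E_C$ is real-linear and is bounded by the supremum of $|J|$ on any fixed neighbourhood of $C$. The fluxes of $\mathcal E_CJ$ vanish. In annuli in $G\setminus C$ it is therefore the real part of a holomorphic function, whose principal part we call that of $\mathcal E_CJ$.

For $x\in G$ with $|x|<r$, take a small circle $C_x$ about $x$ and put
$$J_x(z)=\frac{\mu\,\overline{(f^0)'(x)}}{z-x},\qquad c_x=\text{the principal part of }\mathcal E_{C_x}J_x\text{ on }|z|=r .$$

Let $K\subset\{|z|<R_1\}$ be a closed disc containing $\{|z|\le r\}$ in its interior. Let $X$ be the space of bounded holomorphic functions outside $K$ that vanish at infinity, with the supremum norm. Give $X^N$ the maximum norm. Call $Y\in X^N$ *regular* if it extends holomorphically across $\partial K$.

**Lemma 4.** *Every regular $Y$ lies in the norm closure of $\mathcal N+\operatorname{span}_{\mathbb R}\{c_x\}$.*

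*Proof.* Let $\lambda$ be a bounded real-linear functional that vanishes on this space. By Hahn–Banach it suffices to show that $\lambda$ vanishes on regular elements. Write $\lambda$ as the real part of a complex functional and apply it to Cauchy's formula. This gives $g_j$ holomorphic in $\operatorname{int}K$ with
$$\lambda(Y)=\sum_j\operatorname{Im}\oint Y_j\,dg_j\qquad(Y\text{ regular}).$$
Let $\hat v_j\in H_0^1(\Omega)$ solve $\operatorname{div}(\gamma_0\nabla\hat v_j)=-\operatorname{div}((\gamma_0-1)\nabla\operatorname{Re}g_j)$. Then $v_j=\operatorname{Re}g_j+\hat v_j$ is a $\gamma_0$-solution in $\operatorname{int}K$. Let $F_j$ be its potential.

On $|z|=r$ we have $[\mathcal E_{C_x}J_{x,j},\hat v_j]=0$, since both functions are harmonic outside and vanish on $\partial\Omega$. Green's formula between $|z|=r$ and $C_x$ now gives
$$0=\lambda(c_x)=\sum_j[\mathcal E_{C_x}J_{x,j},v_j]=\sum_j\operatorname{Im}\oint_{C_x}J_{x,j}\,dF_j=2\pi\mu\operatorname{Re}\sum_j\overline{(f_j^0)'(x)}F_j'(x).$$
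Polarizing this real-analytic identity, we get for $x,y$ in a small disc
$$\sum_j\Big(\overline{(f^0_j)'(y)}F_j'(x)+\overline{F_j'(y)}(f_j^0)'(x)\Big)=0 .$$
By Lemma 2 the vectors $(f^0)'(y)$ span $\mathbb C^N$. Hence $F'=\mathsf A(f^0)'$ for a constant matrix $\mathsf A$, and substitution gives $\mathsf A+\mathsf A^*=0$. Write $\mathsf A=\mathsf A_1+i\mathsf A_2$ with real matrices, so that $\mathsf A_1$ is antisymmetric. Since $(F-\mathsf A_1f^0)'=i(\mathsf A_2f^0)'$, Lemma 2 shows that $v-\mathsf A_1u^0$ is constant.

The function $\hat v\in H_0^1$ is determined by $\Delta\hat v=-\operatorname{div}((\gamma_0-1)\nabla v)$. The difference between $u^0$ and the harmonic extension of $\varphi$ is determined by $u^0$ in the same way. It follows that $dg=\mathsf A_1dh$. Thus $\lambda(Y)=\frac12\sum_{j,l}(\mathsf A_1)_{jl}\,\omega(Y)_{jl}$ for regular $Y$. This vanishes on $\mathcal N$, hence for all regular $Y$. ∎

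## 3. Thin rings

### 3.1. Geometry

Take distinct complex numbers $\sigma_1,\dots,\sigma_m$ of modulus one. Let $K_\alpha$ be the closed unit disc centred at $a\sigma_\alpha$, with $a>0$ so small that each $K_\alpha$ is as in §2.3. Let $X_\alpha$ be the corresponding space. For each $\alpha$ use the periodic coordinate
$$z=\sigma_\alpha(a-e^w),\qquad w=s+i\theta,\quad|\theta|\le\pi,$$
so that $K_\alpha=\{s\le0\}$.

The point $w=0$ is interior to all the other discs, and the point $w=i\pi$ is exterior to all of them. Choose a closed disc $E'_\alpha$ about the first point that lies in the interior of all the other discs. By convexity,
$$\Sigma_\alpha:=\operatorname{conv}\big(E_\alpha'\cup\{|z|\le r\}\big)\subset\operatorname{int}K_{\alpha'}\qquad(\alpha'\ne\alpha).\tag{3}$$
Choose $\beta\in(0,1)$ so small that:

* the disc $\{s\le\beta\}$ lies in $\{|z|<R_1\}$;
* $E_\alpha:=\{0\le s\le\beta,\ s+|\theta|\le2\beta\}$ lies in $\operatorname{int}E'_\alpha$;
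* the segment $\{0\le s\le\beta,\ \theta=\pi\}$ of each index misses the discs $\{s\le\beta\}$ of the other indices.

Put $V_\alpha=\{0<s<\beta,\ s+|\theta|>2\beta\}$. We now fix $\alpha$ and often omit it. A dot denotes $d/dw$. Define
$$\Phi(w,b)=\frac{\mu}{1-\mu^2}\Big(\overline{\dot f^0(2b-\bar w)}+\mu\dot f^0(w)\Big)\in\mathbb C^N .$$
As $b$ ranges over any interval in $(0,\beta/4)$, the vectors $\Phi(0,b)$ span $\mathbb C^N$. Otherwise a nontrivial complex combination of the $\dot f^0_j$ would be constant on a segment, hence constant. By periodicity of $f^0$ it would be zero, contrary to Lemma 2.

We can therefore choose
$$0<b_0<b_1<\dots<b_N<b_{N+1}=\beta,\qquad b_{l+1}>4b_l,$$
so that the matrix $\Phi(w)$ with columns $\Phi_l(w)=\Phi(w,b_l)$, $1\le l\le N$, is invertible at $w=0$. Its determinant has isolated zeros, so it has none on some circle $s=s_0$ with $s_0$ arbitrarily small. Change the radius of $K_\alpha$ to $e^{s_0}$ and shift $w,b_0,\dots,b_N$ accordingly. All the conditions above persist. Thus we may assume that **$\Phi$ is invertible near $s=0$**.

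Let $p\in X^N$ with $\|p\|\le1/4$. For small $\varepsilon>0$ and $1\le l\le N$ define
$$d_l(w)=b_l-s-\varepsilon(1+\operatorname{Re}p_l(w)),\qquad T_l=\{d_l<0,\ s<b_l\}.$$
The ring $T_l$ lies between the circle $s=b_l$ and the analytic curve $d_l=0$, which is a graph over $\theta$.

Let $\mathcal X\subset G\cap\{|z|<r\}$ be finite, and let $t$ range over a compact subset of $(0,\infty)^{\mathcal X}$. For $\kappa=(p,t)$ put
$$Z_\kappa=\bigcup_lT_l\ \cup\bigcup_{x\in\mathcal X}\{|z-x|^2<\varepsilon t_x\},\qquad\gamma_\kappa=\gamma_0+(k-1)\chi_{Z_\kappa}.$$
Constants below are independent of $\kappa$ and of small $\varepsilon$.

### 3.2. Continuation through the rings

Fix $l$ and put $w^*=2b_l-\bar w$. For $0<s\le3b_l/2$, the equation
$$\tau=w^*-\varepsilon\big(2+\overline{p_l(w)}+p_l(\tau)\big)$$
has a unique solution $\tau_l(w)$ within $3\varepsilon$ of $w^*$. This follows by contraction, since $\dot p_l$ is bounded there. The iterates, and hence $\tau_l$, are antiholomorphic. Define the holomorphic map
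$$\psi_l(w)=\tau_l(w)^*=w+\varepsilon\zeta_l(w),\qquad\zeta_l=2+p_l+\overline{p_l\circ\tau_l},\qquad|\zeta_l-2|\le\tfrac12 .\tag{4}$$
Direct substitution gives
$$d_l(\tau_lw)=-d_l(w),\qquad\tau_lw-w=2d_l(w)+\varepsilon\big(p_l(w)-p_l(\tau_lw)\big).$$
Since $p_l$ is bounded and $\operatorname{Re}\tau_lw\ge b_l/3$, we have $|p_l(w)-p_l(\tau_lw)|\le C|w-\tau_lw|$. Therefore
$$\tau_lw-w=2d_l(w)(1+O(\varepsilon)).\tag{5}$$
So $\tau_l$ is the Schwarz reflection in the inner boundary of $T_l$.

The closed rings divide $\{0<s<\beta\}$ into *gaps*, numbered $0,\dots,N$ from the inside.

**Lemma 5.** *Let $V$ be $\{0<s<\beta\}$ or $V_\alpha$. Let $f$ be bounded and continuous on $V$ and satisfy (1) there for $\gamma_\kappa$. The restriction of $f$ to gap $l$ extends to a holomorphic function $F_l$ on $V\cap\{d_{l+1}>0\}$, or on $V$ if $l=N$. We have $|F_l|\le C\sup|f|$, and for $l\ge1$*
$$F_l(w)=\mu^2F_l(\psi_lw)+(1-\mu^2)F_{l-1}(w)+\mu\,\overline{F_l(w^*)-F_l(\tau_lw)}\quad\text{on }V\cap\{d_l>0\}.\tag{6}$$

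*Proof.* Put $F_0=f$ and suppose $F_{l-1}$ is constructed. Adding to $w$ a number with $\operatorname{Re}\ge|\operatorname{Im}|$ does not decrease $s+|\theta|$. Hence $w^*\in V$ whenever $w\in V$ and $s\le b_l$. By (4) and (5), also $\psi_lw,\tau_lw\in V$ if $d_l(w)\ge0$. All these points have real part below $3b_l$.

Define $F_l=f$ in gap $l$, and
$$F_l(w)=f(w)-\mu\overline{f(w)}+\mu\overline{f(w^*)}\qquad\text{on }V\cap\overline{T_l}.\tag{7}$$
The definitions agree on $s=b_l$, so $F_l$ is holomorphic where $d_l<0$.

Where $d_l>0$, use (6) as a recursive definition. The points $w^*$ and $\tau_lw$ lie in $\{d_l<0\}$, and $\psi_l$ increases $s$ by more than $\varepsilon$, so the recursion terminates. Summing a geometric series with ratio $\mu^2$ gives the bound.

On $d_l=0$ we have $\tau_lw=w$ and $\psi_lw=w^*$. Writing $A=f(w^*)$, the right side of (6) becomes
$$\mu^2A+(1-\mu^2)f+\mu\bar A-\mu(\bar f-\mu f+\mu A)=f-\mu\bar f+\mu\bar A,$$
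which agrees with (7). Hence, if $F_l$ is holomorphic for $s>s_1$, then (6) and Morera's theorem show that it is holomorphic for $s>s_1-\varepsilon$. Start from $s_1=b_l$ and iterate. ∎

### 3.3. An expansion that is uniform up to $\partial K$

From now on, bounded sets of holomorphic functions carry the topology of locally uniform convergence, and *continuous* refers to this topology. Closed balls of $X$ are then compact and metrizable.

Call a real-linear operator on $X^N$ *smoothing* if it is continuous on bounded sets and maps boundedly into the bounded holomorphic functions on $\{s>-c\}$ for some $c>0$.

Let $\mathcal A=\{0<s<2b_0\}$. For $F$ bounded and holomorphic on $\{0<s<3b_0\}$, and for $y\in X$, put
$$\mathcal D_lF=\frac{F-\mu^2F\circ\psi_l}{1-\mu^2}\ \text{ on }\mathcal A,\qquad A_ly=P\mathcal D_ly\in X.$$
Cauchy's estimate gives $\mathcal D_lF-F=O(\varepsilon\|F\|)$ on $b_0/4\le s<2b_0$. By Cauchy's formula, the principal part of this difference is $O(\varepsilon\|F\|)$ on $s\ge b_0/2$, and its remaining part is $O(\varepsilon\|F\|)$ on all of $\mathcal A$. Hence
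$$A_ly=\mathcal D_ly+O(\varepsilon\|y\|)\ \text{ on }\mathcal A,\qquad A_ly=y+O(\varepsilon\|y\|)\ \text{ on }s\ge b_0/2.\tag{8}$$
The first estimate and the maximum principle give $\|P(y\circ\psi_l)\|\le(1+C\varepsilon)\|y\|$. So $A_l$ is invertible by a Neumann series, and for small $\varepsilon$ the norms $\|A_l^{\pm1}\|$ are bounded in terms of $\mu$ alone. The series also shows that $A_l^{\pm1}y$ is jointly continuous in $(p,y)$ on bounded sets.

Since $F-PF$ is bounded and holomorphic on the whole disc $\{s<3b_0\}$, it changes by $O(\varepsilon\|F\|)$ on $\mathcal A$ under $\mathcal D_l$. Thus
$$P\mathcal D_lF=A_lPF+O(\varepsilon\|F\|)\quad\text{in }X.\tag{9}$$
Suppose now that $F$ is holomorphic and $O(1)$ on the larger annulus $\{-c<s<3b_0\}$, and that $\|y\|=O(1)$. Then $F\circ\psi_l-F=O(\varepsilon)$ on $\mathcal A$. So (8) and (9) give the following estimates in $X$, first for $A_l$ and consequently for its inverse:
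$$A_l^{\pm1}PF=PF+O(\varepsilon),\qquad A_l^{\pm1}P(Fy)=P(F\,A_l^{\pm1}y)+O(\varepsilon).\tag{10}$$

**Proposition 6.** *Put $q_l=A_N^{-1}\cdots A_l^{-1}p_l$. Then $S(\gamma_\kappa)$ extends to an element of $X^N$, and*
$$\varepsilon^{-1}S(\gamma_\kappa)=Y_0+Lq+\sum_{x\in\mathcal X}t_xc_x+\rho(\kappa),\qquad\|\rho(\kappa)\|\le C\varepsilon.\tag{11}$$
*Here $Y_0$ is regular, and $Lq=P(\Phi q)+L_1q$ with $L_1$ smoothing. Neither $Y_0$ nor $L$ depends on $\varepsilon$, $\kappa$ or $\mathcal X$. For fixed $\varepsilon$, the remainder $\rho$ is continuous.*

*Proof.* Let $u$ and $f$ be the vectors of solutions and potentials for $\gamma_\kappa$. Apply Lemma 5 on the full annulus and put $e_l=(F_l-f^0)/\varepsilon$. Then $S(\gamma_\kappa)=\varepsilon Pe_N\in X^N$. We regard $e_0=(f-f^0)/\varepsilon$ as defined everywhere inside the first ring.

*Step 1: estimates away from $Z_\kappa$.* We have $|Z_\kappa|=O(\varepsilon)$, and $\nabla u^0$ is bounded on $Z_\kappa$. The energy estimate gives $\|\nabla(u-u^0)\|_{L^2}=O(\varepsilon^{1/2})$, so $\|\nabla u\|_{L^1(Z_\kappa)}=O(\varepsilon)$.

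Fix a compact subset of $G$ that avoids $\mathcal X$ and the circles $s=b_l$, $1\le l\le N$. For a vector field $\mathbf g\in L^2$ supported there, let $\phi\in H_0^1(\Omega)$ solve $\operatorname{div}(\gamma_0\nabla\phi)=\operatorname{div}\mathbf g$. Since $\phi$ is harmonic in a fixed neighbourhood of $Z_\kappa$,
$$\Big|\int\mathbf g\cdot\nabla(u_j-u_j^0)\Big|=\Big|(k-1)\int_{Z_\kappa}\nabla u_j\cdot\nabla\phi\Big|\le C\varepsilon\|\mathbf g\|_{L^2}.$$
By duality and interior estimates, $(f-f^0)'=O(\varepsilon)$ on every such compact set. Thus $e_0=O(1)$ on $\{|z|\ge r,\ s\le3b_0\}$, and $\dot e_l=O(1)$ on $\{5b_l/4\le s\le3b_l\}$ for $l\ge1$.

*Step 2: uniform bounds.* For $w\in\mathcal A$, Step 1 and (4) give
$$F_l(w^*)-F_l(\tau_lw)=\varepsilon\overline{\zeta_l}\,\dot f^0(w^*)+O(\varepsilon^2),\qquad f^0\circ\psi_l-f^0=\varepsilon\zeta_l\dot f^0+O(\varepsilon^2).$$
Put $\tilde p_l(w)=\overline{p_l(2b_l-\bar w)}$, and define $\tilde q_l$ likewise. Then (6) becomes
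$$\mathcal D_le_l=e_{l-1}+\Phi_l\,(2+p_l+\tilde p_l)+O(\varepsilon)\quad\text{on }\mathcal A.\tag{12}$$

We claim that $e_l=O(1)$ on $\{0<s\le3b_l\}$. This holds for $l=0$; assume it for $l-1$. The formula for $\mathcal D_le_l$ defines a holomorphic function for $0<s\le3b_l/2$, which is $O(1)$ on $\mathcal A$ by (12). On the circle $s=3b_l/2$ it equals $e_l+O(\varepsilon)$ and has bounded oscillation, by Step 1. Its mean there equals its mean on $s=b_0$, so it is $O(1)$ on that circle.

Hence $e_l=O(1)$ on $\{5b_l/4\le s\le3b_l\}$, and $\mathcal D_le_l=O(1)$ on $\{0<s\le3b_l/2\}$ by the maximum principle. Iterating $e_l=(1-\mu^2)\mathcal D_le_l+\mu^2e_l\circ\psi_l$ proves the claim.

*Step 3: principal parts.* By (9) and (12),
$$A_lPe_l=Pe_{l-1}+P\big(\Phi_l(2+\tilde p_l)\big)+P(\Phi_lp_l)+O(\varepsilon).$$
Estimate (10) applies with $F$ equal to $e_0$, $\Phi_l(2+\tilde p_l)$ or $\Phi_l$. Also $q_l=p_l+O(\varepsilon)$ on $s\ge b_0/2$, by (8). Solving the recursion gives
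$$Pe_N=Pe_0+PJ(q)+O(\varepsilon),\qquad J(q):=\sum_l\Phi_l\,(2+q_l+\tilde q_l).\tag{13}$$
Near the circle $C_0=\{s=b_0\}$ we have $\mathcal D_le_l=e_l+O(\varepsilon)$. Summing (12) gives $e_N-e_0=J(q)+O(\varepsilon)$ there.

*Step 4: the term $Pe_0$.* In the small disc about $x\in\mathcal X$ write $f=g+\mu\bar g$ with $g$ holomorphic. Let $\hat z=x+\varepsilon t_x/\overline{(z-x)}$ be the inversion in its boundary. The function $f(z)-\mu\overline{g(\hat z)}$ continues $g$ holomorphically beyond a fixed small circle $C_x$. So the principal part of $f$ on $C_x$ is $\mu\,\overline{g(\hat z)-g(x)}$, and its remaining part is $g$ plus a constant. Step 1 gives $g'=(f^0)'+O(\varepsilon)$ near $x$. The principal part of $e_0$ on $C_x$ is therefore $t_xJ_x+O(\varepsilon)$.

Now modify $(u-u^0)/\varepsilon$. Outside $C_0$, replace it by its harmonic continuation from the outermost gap. Inside each $C_x$, replace it by the harmonic function obtained by removing its principal part. By uniqueness, the result is
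$$\mathcal E_{C_0}\big(J(q)+O(\varepsilon)\big)+\sum_x\mathcal E_{C_x}\big(t_xJ_x+O(\varepsilon)\big).$$
Let $\mathcal KJ$ denote the principal part of $\mathcal E_{C_0}J$ on $|z|=r$. Then
$$Pe_0=\mathcal KJ(q)+\sum_xt_xc_x+O(\varepsilon).$$
Together with (13) this proves (11), with
$$Y_0=(P+\mathcal K)J(0),\qquad Lq=(P+\mathcal K)\big(J(q)-J(0)\big).$$
The terms of $L$ involving $\mathcal K$ or $\tilde q_l$ are smoothing. Finally, $\gamma_\kappa$ depends continuously on $\kappa$ in measure. So $S(\gamma_\kappa)$ is continuous by (S1) and Vitali's theorem, and hence so is $\rho$. ∎

## 4. Prescribing the exterior fields

**Proposition 7.** *There are a finite set $\mathcal X$, numbers $\delta,t_*>0$ and compact boxes $I_\alpha\subset[1,\infty)^{\mathcal X}$ with the following property. Put*
$$\mathcal P_\alpha=\{p\in X_\alpha^N:\|p\|\le\tfrac14\}\times I_\alpha,\qquad Y_*=\Pi\Big(\varepsilon t_*\sum_{x\in\mathcal X}c_x\Big).$$
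*For all small $\varepsilon$ and every $\alpha$ there is a continuous map*
$$\mathcal T_\alpha:\mathcal P_\alpha\times\{\xi\in X_\alpha^N:\|\xi\|\le\delta\varepsilon\}\to\mathcal P_\alpha$$
*such that $\mathcal T_\alpha(\kappa,\xi)=\kappa$ implies $S(\gamma_\kappa)\equiv Y_*+\xi$.*

*Proof.* We first invert the linear part of (11). Put $R_0y=P(\Phi^{-1}y)$, computed on a thin annulus $0<s<c$. We have
$$P(\Phi R_0y)=y-P\big(\Phi\,(I-P)(\Phi^{-1}y)\big),$$
so $LR_0=I+L_2$ with $L_2$ smoothing. Truncations of the Laurent series of $L_2y$ approximate $L_2$ in operator norm. Apply Lemma 4 to a real basis of the Laurent polynomials occurring in one such truncation. This gives $L_2=L_3+L_4$, where $\|L_4\|\le1/2$ and $L_3$ has finite-dimensional range in $\mathcal N+\operatorname{span}\{c_x\}$. Both operators are continuous on bounded sets.

Since $(LR_0-L_3)(I+L_4)^{-1}=I$, we obtain bounded real-linear maps $\mathbf q$ and $\mathbf t_x$, for finitely many $x$, such that
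$$L\mathbf q(y)+\sum_x\mathbf t_x(y)c_x\equiv y\qquad(y\in X^N).\tag{14}$$
The Neumann series shows that they are continuous on bounded sets.

Choose $\delta$ so that, for every $\alpha$, all $p$ and all small $\varepsilon$, the bound $\|y\|\le3\delta$ implies
$$|\mathbf t_x(y)|\le1,\qquad\|A_l\cdots A_N\mathbf q_l(y)\|\le\tfrac14.$$
Next, by Lemma 4, choose finitely many real numbers $t^\alpha_x$ with
$$Y_0+\sum_xt_x^\alpha c_x\equiv Y_1,\qquad\|Y_1\|\le\delta.$$
Let $\mathcal X$ consist of all points used for any $\alpha$, with unused coefficients set to zero. Put $t_*=2+\max_{\alpha,x}|t^\alpha_x|$ and
$$I_\alpha=\{t:|t_x-t_x^\alpha-t_*|\le1\text{ for all }x\}.$$

For small $\varepsilon$ we have $\|\rho(\kappa)\|\le\delta$ on $\mathcal P_\alpha$. Given $\kappa=(p,t)$ and $\xi$, form the operators $A_l$ from $p$. Put $y=\xi/\varepsilon-Y_1-\rho(\kappa)$ and
$$\mathcal T_\alpha(\kappa,\xi)=\Big(\big(A_l\cdots A_N\mathbf q_l(y)\big)_l,\ \big(t_x^\alpha+t_*+\mathbf t_x(y)\big)_x\Big).$$
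This is a continuous map into $\mathcal P_\alpha$. At a fixed point, the vector $q$ of Proposition 6 equals $\mathbf q(y)$. Then (11) and (14) give
$$\varepsilon^{-1}S(\gamma_\kappa)\equiv Y_1+y+t_*\sum_xc_x+\rho(\kappa)=\xi/\varepsilon+t_*\sum_xc_x.\qquad∎$$

We now **fix** $\varepsilon$, also so small that every $Z_\kappa$ has area less than $\eta/4$ in $\Omega$.

## 5. From rings to analytic Jordan domains

All modifications will be made in the open set
$$W_\alpha=\operatorname{int}\Sigma_\alpha\cap\big(\{s<0\}\cup\{s<\beta/2,\ |\theta|<\beta\}\big)\subset K_\alpha\cup E_\alpha .$$
It contains $\{|z|<r\}$, the sector $\{0\le s<\beta/2,\ |\theta|<\beta\}$, and the segment of $\theta=0$ joining them. It does not meet $V_\alpha$.

**Lemma 8.** *For each $\alpha$ and each $n\ge1$ there are domains $D_\kappa^n$ and homeomorphisms $\Theta^n_\kappa(z)=z+O(1/z)$ of $\mathbb C$, indexed by $\kappa\in\mathcal P_\alpha$, with the following properties.*

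1. *$D^n_\kappa\Subset\{s<\beta/2\}$ is the interior of a regular analytic Jordan curve, and it meets the segment $\{0<s<\beta,\ \theta=\pi\}$.*
2. *$\Theta_\kappa^n$ and its inverse are conformal outside a compact subset of $W_\alpha$, and $(\Theta_\kappa^n)^{-1}(D^n_\kappa)\cap V_\alpha=Z_\kappa\cap V_\alpha$.*
3. *As functions of $\kappa$, $\chi_{D_\kappa^n}$ is continuous in $L^1$ and $\Theta_\kappa^n$ is continuous in the uniform distance.*
4. *As $n\to\infty$, uniformly in $\kappa$,*
$$\sup_z|\Theta^n_\kappa(z)-z|\to0,\qquad\big|D^n_\kappa\triangle(Q_\alpha^n\cup O\cup Z_\kappa)\big|\to0,$$
*and $f^{D^n_\kappa}-f^{\gamma_\kappa}\to0$ locally uniformly in $U$.*

*Proof.* If $\kappa_n\to\kappa$, then both $\gamma_{\kappa_n}$ and the conductivity of the inclusion $Q_\alpha^n\cup O\cup Z_{\kappa_n}$ $H$-converge to $\gamma_\kappa$. By (S1) and compactness of $\mathcal P_\alpha$, the last assertion in 4 therefore holds with $Q_\alpha^n\cup O\cup Z_\kappa$ in place of $D^n_\kappa$. For fixed $n$, the same argument shows that changing these inclusions on sets of sufficiently small measure changes their potentials arbitrarily little, uniformly in $\kappa$.

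It thus suffices to fix $n$ and obtain 1–3 with the symmetric difference and $\sup|\Theta(z)-z|$ arbitrarily small, uniformly in $\kappa$.

*A smooth reference domain.* Fix $\kappa_0=(0,t^0)\in\mathcal P_\alpha$, whose rings are round. Approximate $Q_\alpha^n$ in measure from inside by finitely many discs with disjoint closures. Cut each ring by a narrow slit along $\theta=\beta/2$. These discs, $O$, the discs about $\mathcal X$ and the slit rings are Jordan domains with disjoint closures.

Join them in a tree by disjoint narrow channels. Consecutive rings are joined along $\theta=0$. The first ring is joined to one of the discs by following $\theta=0$ into $\{|z|<r\}$. The discs are joined to each other inside $\{|z|<r\}$. After rounding corners we have a smooth Jordan domain $D^0$. It coincides with the round rings outside a compact subset of $W_\alpha$, and the area changed is as small as we wish.

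*Dependence on $\kappa$.* The inner boundary of $T_l$ is a graph $s=b_l-\varepsilon-\varepsilon\lambda_l(\theta)$ with $|\lambda_l|\le1/4$. By the implicit function theorem, $\lambda_l$ is holomorphic in a fixed complex strip and continuous in $p$. Take $\chi\in C_c^\infty(-1,1)$ with $\chi(0)=1$ and $|\chi'|\le2$. Near the ring define
$$\Psi_\kappa(s,\theta)=\Big(s-\varepsilon\lambda_l(\theta)\,\chi\big(\tfrac{s-b_l+\varepsilon}\varepsilon\big),\ \theta\Big).$$
Near $x\in\mathcal X$, let $\Psi_\kappa$ be a compactly supported radial diffeomorphism, smooth in $t_x$, that takes the radius $\sqrt{\varepsilon t_x^0}$ to $\sqrt{\varepsilon t_x}$. Elsewhere let it be the identity.

These diffeomorphisms preserve $W_\alpha$, are continuous in $\kappa$ in every $C^j$ norm, and map $Z_{\kappa_0}$ onto $Z_\kappa$. They do not depend on $D^0$. So $\Psi_\kappa(D^0)$ approximates $Q_\alpha^n\cup O\cup Z_\kappa$ uniformly in measure. It coincides with $Z_\kappa$ outside a fixed compact subset of $W_\alpha$.

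*Making the boundary analytic.* Parametrize $\partial D^0$ periodically by arclength as $\Gamma(x)$, and put $\Gamma_\kappa=\Psi_\kappa\circ\Gamma$. Choose a smooth periodic cutoff $\chi_0$ equal to 1 near $\{x:\Gamma(x)\notin W_\alpha\}$ and supported in the open intervals on which $\Gamma$ follows the round rings. Near this support, $\Gamma_\kappa$ extends holomorphically, continuously in $\kappa$. Define
$$\Xi_\kappa(x+iy)=\chi_0(x)\Gamma_\kappa(x+iy)+(1-\chi_0(x))\big(\Gamma_\kappa(x)+iy\Gamma_\kappa'(x)\big).$$
On $y=0$ this map is an embedding with nonzero complex-linear differential. For small $y_0$, uniformly in $\kappa$, it is therefore a diffeomorphism of the periodic strip $|y|\le y_0$ onto its image, with dilatation $O(y_0)$. It is conformal where $\chi_0$ is locally 1.

Let $\Theta_\kappa$ be the map from (S2) whose dilatation equals that of $\Xi_\kappa^{-1}$ on this image and vanishes elsewhere. Then $\Theta_\kappa\circ\Xi_\kappa$ is conformal. Hence
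$$D_\kappa=\Theta_\kappa(\Psi_\kappa(D^0))$$
has a regular analytic boundary. The dilatation is supported in a fixed compact subset of $W_\alpha$, and it converges almost everywhere when $\kappa$ converges. By (S2), $\Theta_\kappa$ is continuous in $\kappa$ and tends uniformly to the identity as $y_0\to0$.

The boundary curves $\Theta_\kappa\circ\Gamma_\kappa$ thus vary continuously with $\kappa$ and are uniformly close to $\Gamma_\kappa$. This gives 3 and the estimate in measure. For small $y_0$ we also get 2 and 1; in particular $D_\kappa$ contains the point $s=b_1-\varepsilon/4$, $\theta=\pi$. ∎

## 6. Proof of Theorem 1

**The unknown common field.** Let $\mathcal B_\alpha$ be the set of $\mathbb C^N$-valued holomorphic functions outside $\Sigma_\alpha$ that vanish at infinity and are bounded by $\delta_1$. For $B_\alpha\in\mathcal B_\alpha$ put
$$\widehat Y=Y_*+\Pi\sum_\alpha B_\alpha,\qquad\widehat Y_\alpha=\widehat Y-B_\alpha .$$
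Then $\omega(\widehat Y)=0$. By (3), $\widehat Y_\alpha$ is holomorphic and uniformly bounded outside a fixed compact subset of $\operatorname{int}K_\alpha$. Fix $\delta_1>0$ so small that $\|\widehat Y_\alpha-Y_*\|_{X_\alpha^N}\le\delta\varepsilon/2$ always holds.

Our unknown $(\kappa_\alpha,B_\alpha)_\alpha$ ranges over the compact convex set
$$\mathcal C=\prod_\alpha(\mathcal P_\alpha\times\mathcal B_\alpha).$$
Let $D_\alpha$ and $\Theta_\alpha$ be given by Lemma 8 for $\kappa_\alpha$ and a large $n$.

**The error caused by the modifications.** On $\{s>3\beta/4\}$ define
$$M_\alpha=\big(S(D_\alpha)-\widehat Y_\alpha\big)\circ\Theta_\alpha-\big(S(\gamma_{\kappa_\alpha})-\widehat Y_\alpha\big).$$
We claim that $M_\alpha$ extends holomorphically to $\mathbb C\setminus(K_\alpha\cup E_\alpha)$, and that its supremum there tends to zero as $n\to\infty$, uniformly on $\mathcal C$.

For the term $\widehat Y_\alpha\circ\Theta_\alpha-\widehat Y_\alpha$ this follows from parts 2 and 4 of Lemma 8. For the remaining terms, smallness on $\{s>3\beta/4\}$ follows from part 4. To treat $V_\alpha$, put
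$$H^\gamma=f^0+(I-P)(f^\gamma-f^0),$$
which is holomorphic on $r<|z|<R$. On $3\beta/4<s<\beta$, with indices omitted,
$$S(D)\circ\Theta-S(\gamma_\kappa)=\big(f^D\circ\Theta-f^{\gamma_\kappa}\big)-\big(H^D\circ\Theta-H^{\gamma_\kappa}\big).$$
By Lemma 8, both brackets tend to zero uniformly on $V_\alpha$. The second is holomorphic there, and the first satisfies the hypotheses of Lemma 5 on $V_\alpha$. That lemma continues the first bracket from the outermost gap to all of $V_\alpha$, with a bound tending to zero. This proves the claim.

By (S1) and part 3 of Lemma 8, $M_\alpha$ depends continuously on the point of $\mathcal C$ near infinity. By Vitali's theorem it does so on its whole connected domain.

**Splitting the error.** We use Vitushkin's localization. Extend $M_\alpha$ by zero on $K_\alpha\cup E_\alpha$. Fix $\chi_\alpha\in C_c^\infty(\operatorname{int}E'_\alpha)$ equal to 1 near $E_\alpha$, and put
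$$M_\alpha''=\chi_\alpha M_\alpha-\frac1{\pi z}*\big(M_\alpha\,\bar\partial\chi_\alpha\big),\qquad M_\alpha'=M_\alpha-M''_\alpha .$$
As distributions, $\bar\partial M''_\alpha=\chi_\alpha\bar\partial M_\alpha$ and $\bar\partial M'_\alpha=(1-\chi_\alpha)\bar\partial M_\alpha$. Hence $M''_\alpha$ is holomorphic off $\operatorname{supp}\chi_\alpha$, and $M_\alpha'\in X_\alpha^N$. Both vanish at infinity, are bounded by $C\sup|M_\alpha|$, and depend continuously on the point of $\mathcal C$.

Fix $n$ so large that the following hold throughout $\mathcal C$:

* $\|M'_\alpha\|\le\delta\varepsilon/2$.
* $M_\alpha''\circ\Theta_\alpha^{-1}\in\mathcal B_\alpha$. Here we use that $\Theta_\alpha^{-1}$ is conformal outside $\Sigma_\alpha$ and that $\Theta_\alpha(\operatorname{supp}\chi_\alpha)\subset E'_\alpha$ for large $n$.
* The map $Y\mapsto\omega(Y\circ\Theta_\alpha^{-1})$ is injective on $\mathcal N$. This holds for large $n$ because $\omega|_{\mathcal N}$ is injective and $\dim\mathcal N<\infty$.

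**The fixed point.** Put $\xi_\alpha=\widehat Y_\alpha-Y_*-M'_\alpha$, so that $\|\xi_\alpha\|\le\delta\varepsilon$. Then
$$(\kappa_\alpha,B_\alpha)_\alpha\longmapsto\big(\mathcal T_\alpha(\kappa_\alpha,\xi_\alpha),\ M_\alpha''\circ\Theta_\alpha^{-1}\big)_\alpha$$
is a continuous map of $\mathcal C$ into itself. By the Schauder–Tychonoff theorem it has a fixed point. At that point $B_\alpha\circ\Theta_\alpha=M_\alpha''$ near infinity, and therefore
$$\big(S(D_\alpha)-\widehat Y\big)\circ\Theta_\alpha=M_\alpha'+S(\gamma_{\kappa_\alpha})-\widehat Y_\alpha=S(\gamma_{\kappa_\alpha})-Y_*-\xi_\alpha .$$
By Proposition 7, the right side is an element $y_\alpha$ of $\mathcal N$. By Lemma 3,
$$\omega(y_\alpha\circ\Theta_\alpha^{-1})=\omega\big(S(D_\alpha)-\widehat Y\big)=0,$$
so $y_\alpha=0$. Thus
$$S(D_1)=\dots=S(D_m)=\widehat Y,$$
and Lemma 3 shows that all $m$ inclusions give the same measurements.

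The domains are distinct, because $D_\alpha$ meets its own segment $\theta=\pi$, which the other domains miss by the choice of $\beta$. For large $n$, statements (a) and (b) follow from part 4 of Lemma 8 and the bounds $|O|,|Z_\kappa|<\eta/4$. In case (b) we also use that the $Q_\alpha^n$ are pairwise disjoint and that $|Q^n_\alpha|\to|Q|/m$.

**Prescribed currents.** Take linearly independent real currents of mean zero in $H^{-1/2}(\partial\Omega)$. Throughout, replace $H_0^1(\Omega)$ by $H^1(\Omega)/\mathbb R$ and zero boundary values by zero normal derivative. Let $\operatorname{Re}h_j$ be the harmonic function with the $j$-th current. The problem defining $\mathcal E_CJ$ remains solvable, since $\operatorname{Re}J$ has zero flux. In Lemma 3 use the symmetry of the Neumann-to-Dirichlet map. Additive constants do not affect principal parts, so the rest of the proof is unchanged. ∎
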